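# The supercritical phase of percolation under the triangle condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borgs, Chayes, van der Hofstad, Slade and Spencer described percolation on finite transitive graphs below and inside the scaling window, assuming the triangle condition. Above the window they bounded the largest cluster only from above. We prove the matching lower bound throughout the slightly supercritical phase, assuming only a bounded triangle diagram. We show that all clusters other than the giants have size $\varepsilon^{-2}$ up to logarithms, and that the giant is unique on edge-transitive and bounded-degree graphs. For the hypercube we find the exact order of the second largest cluster. The same estimate gives the exponent $\gamma'=1$ on high-dimensional lattices.

## 1. Introduction

Let $G$ be a connected vertex-transitive graph of finite degree $\Omega$. It is either finite, with $V$ vertices, or infinite and unimodular. In bond percolation with parameter $r$, let $K_x$ be the cluster of $x$, and let $K=K_o$ for a fixed vertex $o$. Put
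$$T_r(x,y)=\mathbb P_r(x\leftrightarrow y),\qquad \chi(r)=\mathbb E_r|K|.$$
The triangle diagram is the matrix power $T_r^3$. On a finite graph, $\mathcal C_1$ and $\mathcal C_2$ denote the two largest clusters.

### Previous results

Borgs, Chayes, van der Hofstad, Slade and Spencer [1] define $p_c$ on a finite graph by $\chi(p_c)=\lambda V^{1/3}$. They assume
$$T_{p_c}^3(x,y)\le \delta_{x,y}+a_0\qquad\text{with $a_0$ small.}\tag{1}$$
For small $\lambda$, this is verified in [2] for the hypercube, Hamming graphs, tori of large dimension, and sufficiently spread-out tori of dimension $d>6$.

For $p=p_c+\varepsilon/\Omega$ with $\varepsilon^3V\to\infty$, they prove $\mathbb E_p|\mathcal C_1|=O(\varepsilon V)$ and $\chi(p)=O(\varepsilon^2V)$. They ask whether $|\mathcal C_1|=o(\varepsilon V)$ is possible under (1), and suggest that a lower bound needs a further hypothesis such as expansion.

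The best later results known to me are the following.

* **Hypercube.** Improving on [3], van der Hofstad and Nachmias [4] proved $|\mathcal C_1|=(2+o(1))\varepsilon V$ and $|\mathcal C_2|=o(\varepsilon V)$ for $V^{-1/3}\ll\varepsilon\ll1$. Their general theorem assumes random walk conditions that exclude tori of fixed dimension. The order of $|\mathcal C_2|$ is known far from the window [5]. Finding it throughout the phase was left open; see [4, 6].
* **High-dimensional tori.** Blanc-Renaudie and Nachmias [7] found the asymptotics of $|\mathcal C_1|$ and $|\mathcal C_2|$ when $\varepsilon^3V\to\infty$ sufficiently slowly. They state the full range as open, and announce work on orders of magnitude for $\varepsilon\ll(\log V)^{-C}$.
* **General transitive graphs.** Easo and Hutchcroft [8] settled uniqueness for supercritical giants of size linear in $V$.
* **Infinite graphs.** Hutchcroft [9] determined the tail of slightly supercritical finite clusters under an $L^2$ boundedness condition, which forces nonamenability. On $\mathbb Z^d$ with $d$ large, the behaviour of these clusters is recorded as open in [10].

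### New results

Our hypothesis on a parameter $q$ involves a constant $B$, which need not be small:
$$2\le\chi(q)<\infty,\qquad T_q^3(o,o)\le B,\qquad \Omega q\le B,\qquad q\le 1-1/B.\tag{H}$$
If (1) holds with $a_0\le1/2$ and $V$ is large, then $q=p_c$ satisfies (H) with $B=2$. Indeed, [1] shows that $p_c\le a_0$ and $\Omega p_c\le(1-a_0)^{-1}$.

**Theorem 1.** Fix $B$ and $\lambda>0$. Consider a sequence of finite connected transitive graphs, with parameters $q$ satisfying (H) and $\chi(q)\ge\lambda V^{1/3}$. Let $p=q+\varepsilon/\Omega$, where $\varepsilon\le1/(4B)$ and $\varepsilon^3V\to\infty$. Put $\theta=\mathbb P_p(|K|\ge\chi(q)^2)$.

Then $\theta\asymp\varepsilon$ and $\chi(p)\asymp\varepsilon^2V$. Moreover, the following hold with high probability, with $c,C>0$ depending only on $B$ and $\lambda$.

**(a)** $c\varepsilon V\le|\mathcal C_1|\le C\varepsilon V$.

**(b)** Every cluster either is a *giant*, with at least $c\varepsilon V$ vertices, or has at most $C\varepsilon^{-2}\log^2(\varepsilon^3V)$ vertices. The giants have total size $(1+o(1))\theta V$. Some other cluster has at least $c\varepsilon^{-2}\log(\varepsilon^3V)$ vertices.

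**(c)** Suppose that every orbit of the automorphism group on edges contains at least a fixed positive fraction of the edges. Then the giant is unique, so
$$|\mathcal C_1|=(1+o(1))\theta V,\qquad c\varepsilon^{-2}\log(\varepsilon^3V)\le|\mathcal C_2|\le C\varepsilon^{-2}\log^2(\varepsilon^3V).$$

Part (a) answers the question of [1]. Part (c) applies to all edge-transitive graphs and all graphs of bounded degree, hence to every example in [2].

Some extra hypothesis is needed in (c). Join two complete graphs on $m$ vertices by a perfect matching, and take $q=(1-m^{-1/3})/m$, so that $\chi(q)\asymp m^{1/3}$. The adjacency matrix $\Gamma$ has simple eigenvalues $m$ and $m-2$, and its other eigenvalues are $0$ and $-2$. The entrywise bound $T_q\le(I-q\Gamma)^{-1}$ therefore gives (H) with $B=2$. Yet with probability bounded below, no matching edge is open and there are two giants.

**Theorem 2.** On the hypercube $\{0,1\}^m$, let $p_c$ be defined with a sufficiently small fixed $\lambda$. Let $p=p_c+\varepsilon/m$, where $\varepsilon\le1/8$ and $\varepsilon^32^m\to\infty$. Then with high probability
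$$|\mathcal C_2|\asymp\varepsilon^{-2}\log(\varepsilon^32^m).$$

Both theorems rest on the following estimate, which holds on finite and infinite graphs.

**Theorem 3.** Assume (H), and let $p=q+\varepsilon/\Omega$ with $0<\varepsilon\le1/(4B)$. There are positive $c_0,c,C,R$, depending only on $B$, such that for $1\le n\le\chi(q)^2$,
$$\mathbb P_p\big(n\le|K|\le c_0\varepsilon\chi(q)^3\big)\le Cn^{-1/2}e^{-c\varepsilon\sqrt n},\tag{2}$$
$$\mathbb P_p\big(n/R\le|K|\le Rn\big)\ge cn^{-1/2}e^{-C\varepsilon^2n}.\tag{3}$$

**Corollary 4.** Let $G$ be infinite, unimodular and transitive, and suppose $T_{p_c}^3(o,o)<\infty$ at its usual critical point $p_c$. For sufficiently small $\varepsilon=p-p_c>0$ and all $n\ge1$,
$$cn^{-1/2}e^{-C\varepsilon^2n}\le\mathbb P_p(n\le|K|<\infty)\le Cn^{-1/2}e^{-c\varepsilon\sqrt n}.$$
Consequently $\mathbb E_p[|K|^k;|K|<\infty]\asymp(p-p_c)^{1-2k}$ for each fixed $k\ge1$. That is, $\gamma'=1$ and $\Delta'=2$.

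This covers $\mathbb Z^d$ for $d\ge11$ and sufficiently spread-out lattices for $d>6$ [11, 12].

We do not identify leading constants, and in general our bounds on $|\mathcal C_2|$ differ by one logarithm. The exponent $\varepsilon\sqrt n$ in (2) cannot be replaced by $\varepsilon^2n$, because finite supercritical clusters in $\mathbb Z^d$ have a subexponential tail [13, §8.6].

The proof has two main parts. Section 2 shows that a cluster of large capacity is unlikely to have moderate size. Sections 3 and 4 show that a cluster of moderate size is unlikely to have small capacity.

### Conventions

Assume (H) from now on, and write
$$T=T_q,\qquad\chi=\chi(q),\qquad p_t=q+t/\Omega,\qquad t_0=1/(4B),\qquad p=p_\varepsilon .$$
Since $\chi\ge2$, path counting gives $\Omega q\ge1/2$. Thus for $|t|\le t_0$,
$$1/4\le\Omega p_t\le2B,\qquad 1-p_t\ge3/(4B).\tag{4}$$
Constants $c,C$ depend only on $B$ in Sections 2–4, and also on $\lambda$ afterwards.

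For a vertex set $A$, let $\partial A$ be the set of ordered pairs $(a,v)$ of neighbours with $a\in A$ and $v\notin A$. Write $f(A)=\sum_{x\in A}f(x)$. A superscript $A$ refers to percolation with $A$ deleted. Thus we have $K_x^A$, $T_r^A$, $T^A=T^A_q$ and $\chi^A(v)=\sum_yT^A(v,y)$, all empty or zero at vertices of $A$.

The *ghost set* $\mathcal G_h$ contains each vertex independently with probability $1-e^{-h}$. Put $M(h)=\mathbb P_q(o\leftrightarrow\mathcal G_h)$.

We freely use the Harris and BK inequalities, Russo's formula [13], and mass transport. We also use that, given $K=A$, the configuration off $A$ is ordinary percolation.

The matrix $T$ is symmetric with row sums $\chi$. It is positive semidefinite, because $\langle f,Tf\rangle=\mathbb E_q\sum_Qf(Q)^2$, where $Q$ runs over clusters. Hence $T^3(x,y)\le B$ for all $x,y$.

## 2. A capacity inequality

For a finite set $A$ and $a\in A$, define
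$$e_A(a)=\frac q\chi\sum_{v:(a,v)\in\partial A}\chi^A(v),\qquad \operatorname{cap}(A)=\sum_{a\in A}e_A(a),\qquad U_A=T1_A .$$
Note that $0\le e_A(a)\le B$.

The first lemma runs the argument of Duminil-Copin and Tassion [14] in the complement of $A$.

**Lemma 5.** If $v\notin A$, $0<t\le t_0$ and $0<h\le t/\chi$, then
$$\mathbb P_{p_t}(K_v^A\cap\mathcal G_h\ne\emptyset)\ge\frac{h\chi^A(v)}{4B}.$$

*Proof.* By exhaustion, we may work in a finite induced subgraph $H$ of $G\setminus A$ containing $v$. For $S\subseteq H$, let $\chi_S$ be the expected size of the cluster of $v$ in $q$-percolation on $S$, with $\chi_S=0$ if $v\notin S$.

Suppose $v\in S$. Splitting a path at its first exit from $S$ and applying BK gives
$$\chi_H\le\chi_S+q\chi\,\varphi(S),\qquad \varphi(S)=\sum_{x\in S,\ y\in H\setminus S,\ x\sim y}\mathbb P_q(v\leftrightarrow x\text{ in }S).$$

Now perform $r$-percolation on $H$, with $r\ge q$. Let $S$ be the set of vertices not connected to $\mathcal G_h$, and put $\mu(r)=\mathbb P_r(v\notin S)$. Given $S$, the edges inside $S$ form ordinary $r$-percolation. An edge $xy$ with $x\in S$ and $y\notin S$ is pivotal for $\{v\notin S\}$ if $v\leftrightarrow x$ in $S$. So Russo's formula gives $\mu'(r)\ge\mathbb E_r\varphi(S)$.

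Let $Q$ be the cluster of $v$ in $H$. Since $ue^{-u}\le1-e^{-u}$,
$$\mathbb E_r\chi_S\le\mathbb E_r[|Q|;v\in S]=\mathbb E_r\big[|Q|e^{-h|Q|}\big]\le\mu(r)/h.$$
Using $\chi_H\le\chi\le1/h$, we obtain
$$q\chi\mu'\ge(1-\mu)\chi_H-\mu/h\ge\chi_H-2\mu/h.$$

If $\mu(p_t)\ge h\chi_H/4$, we are done. Otherwise $\mu'\ge\chi_H/(2q\chi)$ on $[q,p_t]$. Then $\mu(p_t)\ge t\chi_H/(2\Omega q\chi)\ge h\chi_H/(2B)$. ∎

The next lemma is a ghost-set version of the cluster repulsion argument in [15, 16].

**Lemma 6.** Let $p'<p$ and $h>0$, and put
$$\psi(A)=\sum_{(a,v)\in\partial A}\mathbb P_{p'}(K_v^A\cap\mathcal G_h\neq\emptyset).$$
For $n\ge1$,
$$\mathbb E_p\big[e^{(p-p')\psi(K)-h|K|};\,n\le|K|<\infty\big]\le\mathbb P_p(|K|\ge n).$$

*Proof.* Write the $p$-configuration as $\omega'\cup\zeta$. Here $\omega'$ has parameter $p'$, and $\zeta$ is independent with parameter $1-e^{-\eta}$, where $\eta=\log\frac{1-p'}{1-p}\ge p-p'$.

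Let $D$ be the set of vertices joined to $\mathcal G_h$ in $\omega'$. Let $K^D\subseteq K$ be the cluster of $o$ in $\omega'\cup\zeta$ after $D$ is deleted. For finite $A\ni o$, let $N_A$ be the number of edges between $A$ and $D$, and put $E_A=\{K=A,\ A\cap\mathcal G_h=\emptyset\}$.

The event $E_A$ occurs exactly when $K^D=A$ and all $N_A$ of these edges are closed in $\zeta$. Condition on $\omega'$, on $\mathcal G_h$, and on $\zeta$ restricted to edges with no endpoint in $D$. This gives
$$\mathbb E[e^{\eta N_A};E_A]=\mathbb P(K^D=A).$$

On $E_A$, the set $D$ equals the set of vertices joined to $\mathcal G_h$ by $\omega'$ in $G\setminus A$. The latter set is independent of $E_A$, and the expected number of edges between it and $A$ is $\psi(A)$. Jensen's inequality now gives
$$\mathbb P_p(K=A)\,e^{-h|A|}\,e^{\eta\psi(A)}\le\mathbb P(K^D=A).$$
Sum over finite $A$ with $|A|\ge n$. ∎

Take $p'=p_{\varepsilon/2}$ and $h=\varepsilon/(2\chi)$. Lemma 5 gives $\psi(A)\ge\varepsilon\operatorname{cap}(A)/(8Bq)$. Lemma 6 then yields our main inequality:
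$$\mathbb E_p\left[\exp\left(\frac{\varepsilon^2\operatorname{cap}(K)}{16B^2}-\frac{\varepsilon|K|}{2\chi}\right);\ n\le|K|<\infty\right]\le\mathbb P_p(|K|\ge n).\tag{5}$$

To bound capacity from below we use the following inequality. It, and its use in Lemma 10, follow ideas of Hutchcroft [9, 17].

**Lemma 7.** For finite $A$, we have $|A|\le\sum_{a\in A}\big(e_A(a)+\chi^{-1}\big)U_A(a)$.

*Proof.* Let $y\notin A$ and $x\in A$. Split a path from $y$ to $x$ at its first entrance to $A$. By BK,
$$T(y,x)\le q\sum_{(a,v)\in\partial A}T^A(y,v)T(a,x).$$
Summing over $x$ and $y$ gives $\chi|A|-\sum_{a\in A}U_A(a)\le\chi\sum_{a\in A}e_A(a)U_A(a)$. ∎

## 3. Consequences of the triangle bound

Write $\|f\|_T=\langle f,Tf\rangle^{1/2}$. Call a summable $f\ge0$ *admissible* if $\|f\|_T^2\le B$. Every $f$ with $0\le f\le T(o,\cdot)$ is admissible, including $\delta_o$.

**Lemma 8.** For admissible $f_1,\dots,f_j$,
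$$\sum_{y_1,\dots,y_j}\prod_if_i(y_i)\;\mathbb P_q\big(y_1,\dots,y_j\text{ lie in one cluster, which meets }\mathcal G_h\big)\le(2j-3)!!\,B^{j-1}\|f_1\|_1M(h),$$
where $(-1)!!=1$.

*Proof.* The operator $T^{3/2}$ maps $\ell^2$ to $\ell^\infty$ with norm at most $B^{1/2}$. Thus $\|T^2f\|_\infty\le B^{1/2}\|f\|_T$.

Apply Stein's interpolation theorem to the family $T^{3z/2}$. On $\operatorname{Re}z=0$ its $\ell^2\to\ell^2$ norm is at most $1$. On $\operatorname{Re}z=1$ its $\ell^2\to\ell^\infty$ norm is at most $B^{1/2}$. (If $T$ is not invertible, use $T+sI$ and let $s\downarrow0$.) At $z=1/3$ we get
$$\|Tf\|_3\le B^{1/6}\|f\|_T .$$
For the pointwise product $w=(Tf)(Tg)$, we have $\|w\|_T^2=\sum_x(Tf)(Tg)(Tw)(x)$. Hölder's inequality therefore gives
$$\|(Tf)(Tg)\|_T\le B^{1/2}\|f\|_T\|g\|_T.$$

Attach a function $w_{\mathfrak t}$ to each rooted binary tree $\mathfrak t$ with labelled leaves. A single leaf $i$ gets $f_i$. A tree whose root has subtrees $\mathfrak s,\mathfrak s'$ gets $(Tw_{\mathfrak s})(Tw_{\mathfrak s'})$. By induction, a tree with $k$ leaves satisfies $\|w_{\mathfrak t}\|_T\le B^{k-1/2}$, and hence $\|T^2w_{\mathfrak t}\|_\infty\le B^k$.

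Also $\|w_{\mathfrak t}\|_1=\langle w_{\mathfrak s},T^2w_{\mathfrak s'}\rangle$. If $\mathfrak t$ contains leaf $1$, take $\mathfrak s$ to be the subtree containing it. A second induction gives $\|w_{\mathfrak t}\|_1\le B^{k-1}\|f_1\|_1$.

Finally we use the tree-graph bound [18]. On the event in the lemma, an open tree joins $y_1,\dots,y_j$ and a ghost vertex. It splits into edge-disjoint, possibly trivial, paths. These form a rooted binary tree with leaves $y_i$, together with a path from its root to $\mathcal G_h$. By BK, the left side is at most $M(h)\sum_{\mathfrak t}\|w_{\mathfrak t}\|_1$, and there are $(2j-3)!!$ trees. ∎

Next we transfer estimates to larger parameters. Changing measure along an exploration goes back to Newman [19]. The iteration in (ii) avoids any loss in the power of the probability.

**Lemma 9.** Let $Y$ be a set of $k\ge1$ vertices.

**(i)** Let $\ell\ge1$ be an integer, and let $E$ be determined by $(|K_y|\wedge\ell)_{y\in Y}$. If $|s\pm t|\le t_0$, then
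$$\mathbb P_{p_s}(E)^2\le e^{Ck\ell t^2}\,\mathbb P_{p_{s-t}}(E)\,\mathbb P_{p_{s+t}}(E).$$

**(ii)** There is $C_1\ge1$ such that, for $-t_0\le s\le0$ and $0<t\le t_0$,
$$\mathbb P_{p_{s+t}}\big(|K_y|\ge t^{-2}\text{ for all }y\in Y\big)\le C_1^k\,\mathbb P_{p_s}\big(y\leftrightarrow\mathcal G_{t^2}\text{ for all }y\in Y\big).$$

*Proof.* (i) From each $y$ in turn, grow an open tree by examining edges that lead to vertices outside the current tree. Reuse earlier answers. Stop when the tree has $\ell$ vertices or cannot grow.

This procedure decides $E$. Each outcome has probability $r^i(1-r)^j$ under $\mathbb P_r$, with $i\le k\ell$ and $j\le k\ell\Omega$. By (4),
$$\frac{p_s^2}{p_{s-t}p_{s+t}}\le1+Ct^2,\qquad\frac{(1-p_s)^2}{(1-p_{s-t})(1-p_{s+t})}\le1+\frac{Ct^2}{\Omega^2}.$$
This proves the inequality for each outcome. Sum over outcomes using Cauchy–Schwarz.

(ii) Let $E_t$ be the event on the left and $F(t)=\mathbb P_{p_{s+t}}(E_t)$. The probability on the right is
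$$H(t)=\mathbb E_{p_s}\prod_Q\big(1-e^{-t^2|Q|}\big),$$
where $Q$ runs over the at most $k$ clusters meeting $Y$. Hence
$$H(2t)\le4^kH(t),\qquad\mathbb P_{p_s}(E_t)\le2^kH(t),\qquad H(t)\ge(1-e^{-t^2})^k.$$

For $t\le t_0/2$, part (i) and $E_t\subseteq E_{2t}$ give $F(t)^2\le C^kH(t)F(2t)$. So for large enough $C_1$,
$$\left(\frac{F(t)}{H(t)}\right)^2\le C_1^k\,\frac{F(2t)}{H(2t)}.$$
Enlarging $C_1$, we also have $F/H\le C_1^k$ on $(t_0/2,t_0]$. Induction over dyadic scales extends this bound to $(0,t_0]$. ∎

**Lemma 10.** For $n,h,u>0$ and $0\le t\le t_0$,
$$M(h)\le C\sqrt h,\qquad\mathbb P_{p_t}(|K|\ge n)\le C(t+n^{-1/2}),\tag{6}$$
$$\sum_y(T(o,y)-u)_+\le Cu^{-1/2}.\tag{7}$$

*Proof.* Apply Lemma 8 to $\delta_o$ and $j$ copies of $T(o,\cdot)$, divide by $h$, and let $h\downarrow0$. With mass transport, this gives
$$\mathbb E_q\sum_{a\in K}U_K(a)^j=\mathbb E_q\big[|K|U_K(o)^j\big]\le(2j-1)!!\,B^j\chi .$$
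Lemma 7, Cauchy–Schwarz and $e_K\le B$ now yield
$$\chi-B\le\big(B\,\mathbb E_q\operatorname{cap}(K)\big)^{1/2}(3B^2\chi)^{1/2}.$$
If $\chi\ge2B$, it follows that $\mathbb E_q\operatorname{cap}(K)\ge c\chi$. Russo's formula then gives
$$\chi'(q)\ge(\chi/q)\,\mathbb E_q\operatorname{cap}(K)\ge c\Omega\chi^2.$$
On an infinite graph, $\chi'$ is read as the lower right derivative.

The same argument applies at every $r\le q$ with $\chi(r)\ge2B$. Integrating the resulting inequality for $-1/\chi$ gives $\chi(p_{-t})\le C/t$. This bound is trivial if $\chi(p_{-t})<2B$.

Lemma 9(ii), with $s=-t$, gives $\mathbb P_q(|K|\ge t^{-2})\le C_1t^2\chi(p_{-t})\le Ct$. Thus $\mathbb P_q(|K|\ge n)\le Cn^{-1/2}$ for all $n$, and
$$M(h)\le\mathbb E_q[1\wedge h|K|]\le C\sqrt h.$$
Lemma 9(ii), with $s=0$, now gives $\mathbb P_{p_t}(|K|\ge t^{-2})\le Ct$. Replace $t$ by $\max(t,n^{-1/2})$ and use monotonicity to obtain (6). If this maximum exceeds $t_0$, the bound is trivial.

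For (7), put $M=M(h)$ and $S(x,y)=\mathbb P_q(x\leftrightarrow y,\ x\not\leftrightarrow\mathcal G_h)$. The row sums of $S$ equal $\mathbb E_q[|K|e^{-h|K|}]\le M/h$. The tree-graph bound gives $S\le T\le S+MT^2$ entrywise. Therefore
$$T^2\le ST+MT^3\le S^2+2MT^3,$$
and so
$$T(x,y)\le(S+MS^2)(x,y)+2BM^2.$$
Choose $h=cu$ so that $2BM^2\le u$. The row sums of $S+MS^2$ are then at most $Cu^{-1/2}$. ∎

**Lemma 11.** Let $X=\{x:|K_x|\ge\varepsilon^{-2}\}$. For admissible $f$,
$$\mathbb E_p\big[e^{c_1f(X)};o\in X\big]\le C\varepsilon\exp(C\varepsilon\|f\|_1),\qquad c_1=\frac1{4BC_1}.$$

*Proof.* Expand the exponential and apply Lemma 9(ii) with $s=0$. The left side is at most
$$C_1\sum_{k\ge0}\frac{(4B)^{-k}}{k!}\sum_{y_1,\dots,y_k}\prod_if(y_i)\;\mathbb P_q\big(o,y_1,\dots,y_k\text{ are each joined to }\mathcal G_{\varepsilon^2}\big).$$

Partition the $k+1$ labelled points according to their clusters and apply BK to the blocks. Put $M=M(\varepsilon^2)$. By Lemma 8, the block containing $o$ and $j\ge0$ other points contributes at most $Mj!(2B)^j$. Any other block, with $j\ge1$ points, contributes at most $M\|f\|_1j!(2B)^j$.

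The exponential formula for set partitions bounds the whole sum by
$$C_1M\Big(\sum_{j\ge0}2^{-j}\Big)\exp\Big(M\|f\|_1\sum_{j\ge1}2^{-j}\Big).$$
Finally, $M\le C\varepsilon$ by (6). ∎

## 4. Proofs of Theorem 3 and Corollary 4

Call a finite set $A$ *$L$-regular* if
$$\sum_{a\in A}(U_A(a)-L)_+\le\frac{|A|}{8B}.$$
Let $N\ge\varepsilon^{-2}$ and $b=1/(32B^2)$.

**Regular clusters.** Suppose $0<L\le b\varepsilon\chi$. For $L$-regular $A$, Lemma 7 and $e_A+\chi^{-1}\le2B$ give
$$|A|\le L\operatorname{cap}(A)+L|A|/\chi+|A|/4.$$
Since $L\le\chi/4$, we get $\operatorname{cap}(A)\ge|A|/(2L)$. The exponent in (5) is then at least $\varepsilon^2|A|/(64B^2L)$. By (5) and (6),
$$\mathbb P_p(N\le|K|<\infty,\ K\text{ is $L$-regular})\le C\varepsilon e^{-c\varepsilon^2N/L}.\tag{8}$$

**Irregular clusters.** Markov's inequality and mass transport give
$$\mathbb P_p(N\le|K|\le2N,\ K\text{ is not $L$-regular})\le8B\,\mathbb E_p\big[(U_K(o)-L)_+;\,N\le|K|\le2N\big].$$
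Let $f=(T(o,\cdot)-L/(4N))_+$. It is admissible, and $\|f\|_1\le C\sqrt{N/L}$ by (7).

When $N\le|K|\le2N$, we have $K\subseteq X$ and $U_K(o)\le f(X)+L/2$. Using $u_+\le e^{c_1u}/c_1$ and Lemma 11, the right side above is at most
$$C\varepsilon\exp\big(C\varepsilon\sqrt{N/L}-c_1L/2\big).$$
So there is $C_2\ge1$ such that, whenever $L^3\ge C_2\varepsilon^2N$,
$$\mathbb P_p(N\le|K|\le2N,\ K\text{ is not $L$-regular})\le C\varepsilon e^{-cL}.\tag{9}$$

**Proof of (2).** Take $L=b\varepsilon\min(\sqrt N,\chi)$ and $c_0=b^3/C_2$. Both (8) and (9) apply when $(c_0\varepsilon)^{-2}\le N\le c_0\varepsilon\chi^3$. For such $N$,
$$\mathbb P_p(N\le|K|\le2N)\le C\varepsilon e^{-c\varepsilon\min(\sqrt N,\chi)}.$$

If $n<(c_0\varepsilon)^{-2}$, then (2) follows from (6). Otherwise, sum over $N=2^jn\le c_0\varepsilon\chi^3$. The terms with $N\le\chi^2$ sum to at most $C\varepsilon e^{-c\varepsilon\sqrt n}$. There are at most $1+\log_2(\varepsilon\chi)$ other terms, each at most $C\varepsilon e^{-c\varepsilon\chi}$. Since $\sqrt n\le\chi$ and $\varepsilon=n^{-1/2}(\varepsilon\sqrt n)$, decreasing $c$ gives (2).

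**Proof of (3).** Choose $r\le q$ with $\chi(r)=\sqrt n$. The tree-graph bound $\mathbb E_r|K|^2\le\chi(r)^3$ gives
$$M(1/n)\ge\mathbb E_r\big[1-e^{-|K|/n}\big]\ge\frac{\chi(r)}n-\frac{\chi(r)^3}{2n^2}=\frac1{2\sqrt n}.$$
By (6), cluster sizes outside $[n/R,Rn]$ contribute at most $C(Rn)^{-1/2}$ to $M(1/n)$. Fix $R$ large. The event $E=\{n/R\le|K|\le Rn\}$ then has $\mathbb P_q(E)\ge n^{-1/2}/4$. Also $\mathbb P_{p_{-\varepsilon}}(E)\le Cn^{-1/2}$, by (6) and monotonicity. Lemma 9(i), with $s=0$ and $t=\varepsilon$, gives (3). ∎

**Proof of Corollary 4.** A finite triangle forces $p_c<1$. We have $\chi(q)<\infty$ for $q<p_c$, and $\chi(q)\to\infty$ as $q\uparrow p_c$ [14, 18]. So (H) holds with a single $B$ for all $q<p_c$ close to $p_c$. Fix $p$ and let $q\uparrow p_c$ in Theorem 3, using (3) with $Rn$ in place of $n$. The moment estimates follow by integrating the tail bounds. ∎

## 5. Proof of Theorem 1(a) and (b)

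Since $\chi^3=\sum_yT^3(o,y)\le BV$, we have $\chi\asymp V^{1/3}$. Put $\Lambda=\varepsilon\chi$, so that $\Lambda^3\asymp\varepsilon^3V\to\infty$.

Call a cluster *large* if its size is at least $\chi^2$, and *giant* if its size exceeds $c_0\varepsilon\chi^3$. Giants are large once $\Lambda$ is large. Let $W$ be the union of the large clusters, so that $\mathbb E_p|W|=\theta V$.

**The gap.** For $\varepsilon^{-2}\le n\le\chi^2$, the expected number of non-giant clusters of size at least $n$ is at most
$$\frac Vn\,\mathbb P_p(n\le|K|\le c_0\varepsilon\chi^3)\le C\varepsilon^3Ve^{-c\varepsilon\sqrt n}.$$
This tends to zero for $n=C'\varepsilon^{-2}\log^2(\varepsilon^3V)$ with $C'$ large, and this $n$ is $o(\chi^2)$. That proves the dichotomy in (b). In particular, with high probability every large cluster is giant.

**The order of $\theta$.** Summing (2) gives
$$\mathbb E_p\big[|K|;|K|\le c_0\varepsilon\chi^3\big]\le C/\varepsilon+C\varepsilon\chi^2e^{-c\Lambda}\le C/\varepsilon.\tag{10}$$
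Lemma 5, with $A=\emptyset$, $t=\varepsilon$ and $h=\varepsilon/\chi$, gives
$$\frac{\varepsilon}{4B}\le\mathbb E_p\big[1-e^{-h|K|}\big]\le\theta+\frac{C\varepsilon}\Lambda .$$
Together with (6), this shows $\theta\asymp\varepsilon$.

**Lemma 12.** Let $n\ge\varepsilon^{-2}$ and $\kappa\ge1$. Let $g:[0,\infty)\to[0,1]$ be $(\kappa/n)$-Lipschitz and vanish on $[n,\infty)$. Put $g_x=g(|K_x|)$. Then
$$\sum_y\operatorname{Cov}_p(g_o,g_y)_+\le C\kappa\varepsilon^2n\,\mathbb E_p[|K|g_o].$$

*Proof.* For $y\notin A$, let $\Delta_A(y)=\mathbb E_p\big(g(|K_y^A|)-g(|K_y|)\big)_+$. Conditioning on $K$ gives
$$\operatorname{Cov}_p(g_o,g_y)\le\mathbb E_p\big[g_o\,(1_{y\in K}+1_{y\notin K}\Delta_K(y))\big].$$

Given $K_y^A=F$, the set $K_y\setminus F$ is the union of the clusters $K_a^F$ over open edges $va$ with $v\in F$ and $a\in A$. These edges and the configuration off $F$ are independent and unaffected by the conditioning. Hence
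$$\Delta_A(y)\le\sum_{(a,v)\in\partial A}\mathbb P_p\big(y\in K_v^A,\ |K_v^A|<n\big)\cdot p\,\frac\kappa n\,\mathbb E_p[|K|\wedge n].$$
By (6), $\mathbb E_p[|K|\wedge n]\le C\varepsilon n$. Summing over $y$ gives $\sum_{y\notin A}\Delta_A(y)\le C\kappa\varepsilon^2n|A|$. ∎

**Concentration.** Take $n=\chi^2$ and $g(u)=(1-u/n)_+$. By (10), the nonnegative variable $1-g_x-1_{x\in W}$ has mean at most $C\varepsilon\Lambda^{-2}$.

Let $0\le w\le\beta/V$ and $\|w\|_1\le1$. Lemma 12 and (10) give
$$\operatorname{Var}_p\sum_xw(x)g_x\le C\beta\varepsilon\chi^2/V\le C\beta\varepsilon^2/\Lambda.$$
Therefore
$$\mathbb E_p\big|w(W)-\theta\|w\|_1\big|\le C\varepsilon\big(\Lambda^{-2}+\sqrt{\beta/\Lambda}\big).\tag{11}$$

With $w=1/V$, we see that $|W|/(\theta V)\to1$ in probability. This ratio is dominated by $\sum_x(1-g_x)/(\theta V)$, which tends to $1$ in $L^2$. Hence
$$|W|/(\theta V)\to1\quad\text{in }L^2.\tag{12}$$

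Together with the gap, this proves (a) and the claim about the total size of the giants. It also gives $\chi(p)\asymp\varepsilon^2V$, since
$$V^{-1}\mathbb E_p|\mathcal C_1|^2\le\chi(p)\le V^{-1}\mathbb E_p|W|^2+C/\varepsilon .$$

**The largest non-giant cluster.** Let $N=a\varepsilon^{-2}\log\Lambda$, with $a>0$ a small constant. Let $g$ equal $1$ on $[N/R,RN]$, vanish outside $(N/(2R),2RN)$, and be linear in between. Put $Z=\sum_xg_x$.

By (3), $\mathbb E_pZ\ge cVN^{-1/2}\Lambda^{-Ca}$. Lemma 12, with $n=2RN$ and $\kappa=4R^2$, gives $\operatorname{Var}_pZ\le C\varepsilon^2N^2\,\mathbb E_pZ$. By Chebyshev's inequality,
$$\mathbb P_p(Z=0)\le C(\log\Lambda)^{5/2}\Lambda^{Ca-3},$$
which tends to zero for small $a$. So with high probability some cluster has size of order $\varepsilon^{-2}\log\Lambda$. This completes (b). ∎

## 6. Proof of Theorem 1(c)

Let $\Pi=T/\chi$, a symmetric Markov kernel. We first show that $\Pi$ carries little mass between distinct giants. We then show that this is impossible unless there is only one giant.

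Put $\delta=\Lambda^{-1/2}$, $p'=p_{(1-\delta)\varepsilon}$ and $p''=p_{(1-2\delta)\varepsilon}$. Couple all parameters monotonically. Clusters are $p$-clusters unless stated otherwise.

**Step 1: few connections between distinct clusters.** For disjoint sets $A,D$ and $a\in A$, $d\in D$, define
$$\Phi_{A,D}(a,d)=q1_{a\sim d}+q^2\sum_{v\sim a,\ u\sim d}T^{A\cup D}(v,u),\qquad\Phi(A,D)=\sum_{a,d}\Phi_{A,D}(a,d).$$
Consider the increasing polynomial
$$J(r)=\mathbb E_p\sum_{(a,v)\in\partial K}\sum_yT_r^K(v,y).$$

Lemma 6 with $n=1$ and Jensen's inequality give $(p-p')\mathbb E_p\psi(K)\le h\chi(p)$. Divide by $h$ and let $h\downarrow0$, to get $J(p')\le\Omega\chi(p)/(\delta\varepsilon)$. By the mean value theorem, we may fix $r\in[p'',p']$ with
$$qJ(r)+q^2J'(r)\le C\chi(p)/(\delta\varepsilon)^2\le CV/\delta^2.$$

Fix $A$ and $y\notin A$, and sample $D=K_y^A$ at parameter $r$. Then $\sum_{(a,v)\in\partial A}T_r^A(v,y)$ is the expected number of edges between $A$ and $D$. By Russo's formula, conditioning on $D$, its derivative in $r$ is at least
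$$\mathbb E\sum_{(a,v)\in\partial A}\ \sum_{(d,u)\in\partial D}T^{A\cup D}(v,u).$$

Given $K=A$, the $r$-clusters outside $A$ are those of ordinary $r$-percolation on $G\setminus A$. Sum over $y$, average over $K$, and use transitivity to obtain
$$\mathbb E\sum_{A,D}|A||D|\,\Phi(A,D)\le V\big(qJ(r)+q^2J'(r)\big)\le CV^2/\delta^2.\tag{13}$$
Here $A$ runs over $p$-clusters, and $D$ over $r$-clusters disjoint from $A$.

**Step 2: from $\Phi$ to $\Pi$.** Let $A,D\subseteq W$ be disjoint. Split a path from $A$ to $D$ at its first visit to $D$ and at its last earlier visit to $A$. By BK,
$$\langle1_A,T1_D\rangle\le\sum_{a\in A,\,d\in D}U_W(a)\,\Phi_{A,D}(a,d)\,U_W(d).$$
Let $\Gamma$ be the adjacency matrix and $\bar\Phi=q\Gamma+q^2\Gamma T\Gamma$, so that $\Phi_{A,D}\le\bar\Phi$. The inequality $uv\le L^2+u^21_{u>L}+v^21_{v>L}$ gives
$$\langle1_A,T1_D\rangle\le L^2\Phi(A,D)+\mathcal E,\qquad\mathcal E=\sum_{x\in W}U_W(x)^21_{U_W(x)>L}\,(\bar\Phi1_W)(x).\tag{14}$$

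We have $q\Gamma\le T$ entrywise. Hölder's inequality for Schatten norms gives
$$\|(\Gamma T\Gamma)(o,\cdot)\|_T^2=V^{-1}\operatorname{tr}(\Gamma T\Gamma T\Gamma T\Gamma)\le\Omega^4V^{-1}\operatorname{tr}T^3\le\Omega^4B.$$
So $f=c(T+\bar\Phi)(o,\cdot)$ is admissible for small $c$, and $\|f\|_1\le C\chi$.

Since $W\subseteq X$, the term $x=o$ of $\mathcal E$ is at most $Cf(X)^31_{f(X)>cL}1_{o\in X}$. Lemma 11 gives $\mathbb E\mathcal E\le C\varepsilon Ve^{C\Lambda-cL}$. Take $L$ to be a large constant multiple of $\Lambda$, so that $\mathbb E\mathcal E\le C\varepsilon V$.

Let $W^-\subseteq W$ be the union of the $r$-clusters of size greater than $c_0\varepsilon\chi^3/2$. Consider the pairs consisting of a giant $A$ and an $r$-cluster $D\subseteq W^-\setminus A$. By (12), with high probability there are at most $C$ such pairs. By (13), the sum of $\Phi(A,D)$ over them has expectation at most $C/(\delta\varepsilon)^2$. Hence (14) gives
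$$\sum_{A\text{ giant}}\langle1_A,\Pi1_{W^-\setminus A}\rangle=O_{\mathbb P}\Big(\frac{\chi}{\delta^2}+\frac{\varepsilon V}\chi\Big)=O_{\mathbb P}\Big(\frac{\varepsilon^2V}\Lambda\Big).$$

To replace $W^-$ by $W$, let $F(s)=\chi^{-2}\mathbb E_s[|K|\wedge\chi^2]$. For $s\in[r,p]$, Russo's formula, together with (6) and (10) at parameter $s$, gives
$$F'(s)\le\frac\Omega{1-s}\,\mathbb E_s\big[|K|;|K|<\chi^2\big]\,F(s)\le C\Omega .$$
Also $\theta\le F(p)$, and $F(r)\le\mathbb P(o\in W^-)+C\varepsilon\Lambda^{-2}$ by (10). Thus $\mathbb E|W\setminus W^-|=o(\varepsilon V)$. We conclude that
$$\max_{A\text{ large}}\ \sum_{x\in W\setminus A}\min\big(\theta^{-1}\Pi1_A(x),1\big)=o_{\mathbb P}(\theta V).\tag{15}$$

**Step 3: an almost invariant function.** Let $w=\min(\Pi(x,\cdot),\beta/V)$. By (7), $\|\Pi(x,\cdot)-w\|_1\le C\beta^{-1/2}$. Applying (11) with $\beta=\sqrt\Lambda$ and summing over $x$ gives
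$$\mathbb E_p\|\theta^{-1}\Pi1_W-1\|_1=o(V).\tag{16}$$

Define an automorphism-invariant probability law $\mathbf Q$ on pairs $(\omega,A)$, consisting of a configuration and one of its large clusters, by
$$\mathbf Q[H]=\frac1{\theta V}\,\mathbb E_p\sum_{A\text{ large}}|A|\,H(\omega,A).$$
Its $\omega$-marginal has density $|W|/(\theta V)$ with respect to $\mathbb P_p$. The quantity in (15) is at most $|W|$, and the norm in (16) is at most $|W|/\theta+V$. By the uniform integrability in (12), their $\mathbf Q$-expectations are $o(\theta V)$ and $o(V)$ respectively.

Under $\mathbf Q$, given $A$, the configuration off $A$ is ordinary percolation. Therefore
$$g_A(x):=\theta^{-1}\mathbf Q(x\in W\setminus A\mid A)=\theta^{-1}\mathbb P_p(|K_x^A|\ge\chi^2)$$
lies in $[0,1]$. Taking conditional expectations given $A$ in the two estimates yields
$$\mathbf Q\sum_xg_A(x)\min\big(\theta^{-1}\Pi1_A(x),1\big)=o(V),\qquad\mathbf Q\big\|\theta^{-1}\Pi1_A-\Pi(1-g_A)\big\|_1=o(V).\tag{17}$$
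Since $0\le\Pi(1-g_A)\le1$, it follows that $\mathbf Q\langle g_A,\Pi(1-g_A)\rangle=o(V)$.

**Step 4: connectivity of $G$.** Put
$$\rho(x,y)=\mathbf Q\big[g_A(x)(1-g_A(y))+g_A(y)(1-g_A(x))\big]\in[0,1].$$
This function is symmetric and invariant under automorphisms. It satisfies the triangle inequality, because $u(1-w)\le u(1-v)+v(1-w)$ for $u,v,w\in[0,1]$. By Step 3,
$$\sigma:=\sum_y\Pi(x,y)\rho(x,y)=o(1),$$
and $\sigma$ does not depend on $x$.

We claim that $\rho=o(1)$ on edges. For $x\sim o$, the triangle inequality gives $\rho(o,x)\le\sigma+\sum_y\Pi(x,y)\rho(o,y)$. Harris's inequality gives $qT(x,y)\le\mathbb P_q(ox\text{ open},\,o\leftrightarrow y)$.

Let $\xi$ be the number of open edges at $o$. Conditioning on these edges gives $\mathbb E_q[\xi^2|K|]\le\mathbb E_q[\xi^2(1+\xi\chi)]\le C\chi$. By Cauchy–Schwarz,
$$\frac1\Omega\sum_{x\sim o}\rho(o,x)\le\sigma+\frac1{\Omega q\chi}\,\mathbb E_q\Big[\xi\sum_{y\in K}\rho(o,y)\Big]\le\sigma+C\sqrt\sigma .$$
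Since $\rho$ is constant on edge orbits, the hypothesis of (c) proves the claim.

We finish with a packing argument of the kind used in [8]. We have $\sum_y\Pi^3(x,y)\rho(x,y)\le3\sigma$ and $\Pi^3(x,y)\le B/\chi^3\le C/V$. So there is a positive $\alpha=o(1)$ such that $\rho\le\alpha$ on edges and every ball $\{y:\rho(x,y)\le\alpha\}$ has at least $cV$ vertices.

Along a path from $x$ to $y$, the function $\rho(x,\cdot)$ starts at a value at most $2\alpha$ and changes by at most $\alpha$ per step. For each integer $j$ with $1\le j\le\rho(x,y)/(4\alpha)$, the path therefore contains a vertex $z_j$ with
$$4j\alpha\le\rho(x,z_j)\le(4j+1)\alpha.$$
The balls of radius $\alpha$ around these vertices are disjoint, so there are at most $1/c$ of them. Hence $\max_{x,y}\rho(x,y)=O(\alpha)=o(1)$.

Let $\bar g_A$ be the average of $g_A$ over the vertices. Averaging $\rho$ gives $\mathbf Q[\bar g_A(1-\bar g_A)]=o(1)$. The second estimate in (17) gives
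$$\mathbf Q\,\Big|\frac{|A|}{\theta V}-(1-\bar g_A)\Big|=o(1).$$
With $\mathbf Q$-probability tending to one, $A$ is giant, so $|A|/(\theta V)\ge c$. It follows that $\bar g_A\to0$ and $|A|/(\theta V)\to1$ in $\mathbf Q$-probability.

By (12), the $\omega$-marginal of $\mathbf Q$ is within $o(1)$ of $\mathbb P_p$ in total variation. So with high probability $|\mathcal C_1|=(1+o(1))\theta V$ and $|W\setminus\mathcal C_1|=o(\varepsilon V)$. There is therefore no second giant. ∎

## 7. Proof of Theorem 2

Take $q=p_c$. The hypercube is edge-transitive and satisfies (1), so Theorem 1 applies with $B=2$. It gives the lower bound, and it shows that $|\mathcal C_2|<\chi^2$ with high probability.

For the upper bound we use the infrared bound of [2, §§5–6]. On the hypercube it implies that the eigenvalue of $T$ on the character indexed by a nonempty $S\subseteq\{1,\dots,m\}$ is at most $Cm/|S|$. The eigenvalue for $S=\emptyset$ is $\chi$.

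Let $|A|\le\chi^2\le C2^{2m/3}$, and let $f$ be supported on $A$. Each coefficient of $f$ in the orthonormal basis of characters has square at most $|A|\|f\|_2^2/V$. At most $2^{0.29m}$ sets $S$ have $|S|\le m/20$. All remaining eigenvalues are at most $C$. Therefore
$$\langle f,Tf\rangle\le\Big(\frac{\chi|A|}V+\frac{Cm2^{0.29m}|A|}V+C\Big)\|f\|_2^2\le C\|f\|_2^2 .$$

Thus the restriction of $T$ to $A\times A$ has bounded operator norm, and $\sum_{a\in A}U_A(a)^2\le C|A|$. Since $(u-L)_+\le u^2/L$, every set of size at most $\chi^2$ is $L$-regular for one constant $L$.

Eventually $L\le b\varepsilon\chi$, so (8) gives
$$\mathbb P_p(n\le|K|\le\chi^2)\le C\varepsilon e^{-c\varepsilon^2n}\qquad(n\ge\varepsilon^{-2}).$$
The expected number of clusters with size in $[n,\chi^2]$ is therefore at most $C\varepsilon^3Ve^{-c\varepsilon^2n}$. This tends to zero for $n=C'\varepsilon^{-2}\log(\varepsilon^3V)$ with $C'$ large. ∎
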